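# Pencils, height domination, and uniform bounds for common preperiodic points in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two endomorphisms of $\mathbb P^N_{\mathbb C}$ of degrees between $2$ and $d$ either have the same preperiodic points, or have all their common preperiodic points on a hypersurface whose degree is bounded in terms of $N$ and $d$. This extends the DeMarco–Krieger–Ye conjecture, recently proved for $N=1$, to all dimensions. We also prove a uniform version of Zhang's fundamental inequality with no non-degeneracy hypothesis. Both results follow from a height inequality for nef adelic line bundles that need not be big.

## 1. Introduction

### 1.1 Previous results

Let $f,g$ be endomorphisms of $\mathbb P^N_{\mathbb C}$ of degree at least $2$. Then either $\operatorname{Prep}(f)=\operatorname{Prep}(g)$, or $\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$ is not Zariski dense. This is due to Baker–DeMarco [BD] for $N=1$ and to Yuan–Zhang [YZ1, YZ2] in general.

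DeMarco, Krieger and Ye [DKY, Conjecture 1.4] conjectured that for $N=1$ the finite intersection has size bounded in terms of the degree. After partial results including [DKY, MS, DM1, GY], this was proved by Ji–Yap [JY] and DeMarco–Mavraki [DM2]. They also prove uniform dynamical Manin–Mumford theorems for split maps of $(\mathbb P^1)^n$. Both proofs rest on a measure rigidity theorem for maps of $\mathbb P^1$.

Less is known for non-split maps. Gauthier–Taflin [GT] obtain uniform bounds for general pairs consisting of a subvariety and a regular polynomial endomorphism. To my knowledge, the strongest result for arbitrary endomorphisms is that of Mavraki–Yap [MY]; see [JY, Theorem 2.1]. It says that if a subvariety $V\subset\mathbb P^N_{\overline{\mathbb Q}}$ satisfies
$$\hat h_f(V)\ge\delta\max\{1,h(f)\},\tag{1}$$
then the points of $V$ with $\hat h_f(x)<\varepsilon\,\hat h_f(V)$ lie in a proper closed subset of bounded degree. The constants depend on $\delta$, $N$, $\deg f$ and $\deg V$.

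### 1.2 New results

**Theorem A.** *For $N\ge1$ and $d\ge2$ there is $\Delta=\Delta(N,d)$ with the following property. If $f,g$ are endomorphisms of $\mathbb P^N_{\mathbb C}$ with degrees in $[2,d]$, then either $\operatorname{Prep}(f)=\operatorname{Prep}(g)$, or $\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$ lies on a hypersurface of degree at most $\Delta$.*

For $N\ge2$ the intersection can be infinite in the second case. For example, $[x^2:y^2:z^2]$ and $[x^2+z^2:y^2:z^2]$ agree on an invariant line, but $[1:1:1]$ is preperiodic only for the first.

The next theorem removes hypothesis (1).

**Theorem B.** *For $N,D\ge1$ and $d\ge 2$ there are $\varepsilon>0$ and $\Delta$ with the following property. Let $f$ be an endomorphism of $\mathbb P^N_{\overline{\mathbb Q}}$ of degree $d$, and let $V$ be an irreducible subvariety of degree at most $D$. Then*
$$\{x\in V(\overline{\mathbb Q}):\hat h_f(x)<\varepsilon\,\hat h_f(V)\}$$
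*lies on a hypersurface of degree at most $\Delta$ that does not contain $V$.*

**Corollary C.** *There is $\Delta'=\Delta'(N,d,D)$ such that, for every such $f$ and $V$, some closed subset $Z\subset V$ has the following properties:*

1. *the degrees of its irreducible components sum to at most $\Delta'$;*
2. *each component has canonical height zero;*
3. *$\hat h_f$ has a positive lower bound on $(V\setminus Z)(\overline{\mathbb Q})$.*

*In particular, an irreducible curve of degree at most $D$ either has canonical height zero or contains at most $\Delta'$ preperiodic points.*

The dynamical Bogomolov conjecture predicts that preperiodic points are dense in subvarieties of height zero. Whenever this holds, $Z$ is the Zariski closure of $V\cap\operatorname{Prep}(f)$. So over $\overline{\mathbb Q}$ a uniform bound on the degree of this closure follows from the non-uniform Bogomolov conjecture. We do not prove that conjecture, and our constants are not explicit.

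These results come from the following inequality. A *variety* is an integral quasi-projective $\mathbb Q$-scheme. For a nonzero rational function $b$, let $\overline B(b)$ be the pullback of $\mathcal O_{\mathbb P^1}(1)$, with its Weil metric, along the pencil $b$. Constant functions are allowed.

**Theorem D.** *Let $\overline M,\overline H$ be nef adelic line bundles on a variety $Y$ of positive dimension. Let $b_1,\dots,b_k\in\mathbb Q(Y)^\times$ with $k\ge0$, and put $\overline B_i=\overline B(b_i)$ and $\overline B=\sum_i\overline B_i$. Suppose that*

- *(i) $\overline M+\overline B$ is big;*
- *(ii) for each $i$, the bundle $\overline M+\overline H+\overline B-\overline B_i$ is not big.*

*Then there is $C>0$ such that $h_{\overline H}\le C\,h_{\overline M}$ on a dense open subset of $Y$.*

Hypothesis (i) and Siu's inequality already give $h_{\overline H}\le C(h_{\overline M}+h_{\overline B})$ on a dense open set. The theorem says that the term $h_{\overline B}$ can be deleted.

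### 1.3 Method

Our starting point is Shang's paper [Sh]. It relates numerical triviality of an adelic line bundle on a quasi-projective variety to pointwise vanishing of its height. It treats higher dimensions by fibering the variety along pencils, following Xie–Yuan [XY].

We use pencils to pass from numerical *degeneracy* to a pointwise height *inequality*. The case $\overline M=0$ of Theorem D is, for nef bundles and on an open set, the implication (a)$\Rightarrow$(b) of [Sh, Theorem 1.2] over a number field. The new step is to use the pencils as bases for digit expansions of small sections. The arithmetic direction is one more pencil, namely $b=2$.

The passage to fiber powers follows [DGH, GGK] and Yuan's notion of potential bigness [Y]. Those works prove bigness in special situations. We never need to decide whether it holds, and we use no classification of exceptional maps.

## 2. Preliminaries

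We use adelic $\mathbb Q$-line bundles over $\mathbb Z$ in the sense of [YZ], written additively. Multiples $\ell\overline L$ are always taken with $\ell$ sufficiently divisible. On a smooth variety $Y$, a section is *small* if its norm is at most $1$ on the whole Berkovich space $Y^{\rm an}$ over $\mathbb Z$. The small sections form a finite set $\widehat H^0(\overline L)$ [YZ, §5.1].

Let $n=\dim Y$. We use the following facts.

**(P1) Positivity** [YZ, §4.1]. Nefness is preserved by sums and pullbacks, and nef bundles have nonnegative heights. Intersection numbers of $n+1$ integrable bundles are multilinear and are unchanged by shrinking $Y$. If $\overline N_1,\dots,\overline N_n$ are nef, and $\overline D$ is either nef or integrable with a nonzero small section, then $\overline D\cdot\overline N_1\cdots\overline N_n\ge0$.

**(P2) Hilbert–Samuel and Siu** [YZ, Theorem 5.2.2]. If $\overline P$ is nef, then
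$$\log\#\widehat H^0(\ell\overline P)=\frac{\overline P^{\,n+1}}{(n+1)!}\,\ell^{n+1}+o(\ell^{n+1}).$$
Thus $\overline P$ is big exactly when $\overline P^{\,n+1}>0$. In that case, for nef $\overline Q$ and large $a$, some multiple of $a\overline P-\overline Q$ has a nonzero small section. In particular $h_{\overline Q}\le a\,h_{\overline P}$ on a dense open set.

**(P3) Deligne pairing** [YZ, Theorem 4.1.3, Lemmas 4.4.3 and 4.6.1]. Let $\pi:X\to S$ be projective and flat, with $S$ smooth and with geometrically integral fibers of dimension $r$. For nef $\overline L$ on $X$, the Deligne pairing $\langle\overline L\rangle^{r+1}$ is nef on $S$ and commutes with base change to smooth varieties. For nef $\overline Q_j$ on $S$ and $s=\dim S$,
$$\overline L^{\,r+1}\cdot\prod_{j=1}^{s}\pi^*\overline Q_j=\langle\overline L\rangle^{r+1}\cdot\prod_{j=1}^{s}\overline Q_j,\qquad \overline L^{\,r}\cdot\prod_{j=0}^{s}\pi^*\overline Q_j=\deg_L(X/S)\prod_{j=0}^{s}\overline Q_j.$$

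**(P4) Canonical bundles** [YZ, Theorem 6.1.1]. Let $S$ be the variety of homogeneous lifts of endomorphisms of $\mathbb P^N$ of a fixed degree at least $2$. Then $\mathcal O(1)$ on $\mathbb P^N\times S$ has a nef invariant adelic extension $\overline L_f$. On each fiber it induces the canonical heights $\hat h_f$ of points and subvarieties.

**(P5) Northcott property** [YZ, Theorem 5.3.1]. Over a finitely generated field of characteristic zero, consider the Moriwaki height attached to an ample line bundle and to a nef and big polarization. There are only finitely many rational points of bounded height.

### Sections as functions

After shrinking $Y$, we may trivialize any finite collection of underlying line bundles. An adelic bundle $\overline D$ is then given by a continuous function $g_{\overline D}$ on $Y^{\rm an}$, and
$$\widehat H^0(\overline D)=\{s\in\mathcal O(Y):|s|\le \exp(g_{\overline D})\}.$$
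For $y\in Y(K)$, with $K$ a number field,
$$h_{\overline D}(y)=\sum_v n_v\,g_{\overline D,v}(y),\qquad n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q].$$

The bundle $\overline B(b)$ is nef, its function is $\log^+|b|$, and its height is the Weil height $h(b(y))$. It satisfies
$$\overline B(b)^2\cdot\overline N_1\cdots\overline N_{n-1}=0\qquad\text{for all nef }\overline N_j.\tag{2}$$
Indeed, on a model, $\overline B(b)$ is trivial along $\{b=\infty\}$, and $\log^+|b|$ vanishes on the support of its curvature. The induction formula gives (2) on models, and one passes to the limit.

Put $\overline E=\overline B(2)$. A sum of at most $2^j$ small sections of $\overline D$ is a small section of $\overline D+j\overline E$.

## 3. Three lemmas

In this section $Y$ is smooth of dimension $n$, with an étale map $x=(x_1,\dots,x_n):Y\to\mathbb A^n$.

**Lemma 1 (forced vanishing).** *Let $\overline D$ be a trivialized adelic bundle, let $y\in Y(\overline{\mathbb Q})$, and let $\gamma>0$. There is $C_1>0$ with the following property. Suppose that $\varphi$ is a rational function regular at $y$, that $s\ne0$, and that both $s$ and $\varphi s$ lie in $\widehat H^0(\ell\overline D)$. Then*
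$$h(\varphi(y))\le\ell\,(h_{\overline D}(y)+\gamma)+C_1\operatorname{ord}_y(s).$$

*Proof.* Let $y\in Y(K)$. For each place $v$ choose $r_v\in(0,1]$ and $\gamma_v\ge0$ as follows. The map $x-x(y)$ identifies a neighborhood of $y$ in $Y(\mathbb C_v)$ with the open polydisc of radius $r_v$, and $g_{\overline D,v}\le g_{\overline D,v}(y)+\gamma_v$ on this neighborhood.

For almost all $v$ we can take $r_v=1$ and $\gamma_v=0$. To see this, define $\overline D$ on a quasi-projective model $\mathcal U$ over $\mathbb Z$ to which the trivialization extends and on which $x$ is étale. For almost all $v$ the point $y$ is $v$-integral on $\mathcal U$, and $g_{\overline D,v}$ vanishes on its residue disc. At the remaining places, continuity lets us arrange $\sum n_v\gamma_v\le\gamma$.

Let $\mu=\operatorname{ord}_y(s)$, and let $a\in K^\times$ be a nonzero Taylor coefficient of $s$ of degree $\mu$. The corresponding coefficient of $\varphi s$ is $\varphi(y)a$. Cauchy's inequalities for $s$ and $\varphi s$ give
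$$\log|a|_v+\log^+|\varphi(y)|_v\le\ell\,(g_{\overline D,v}(y)+\gamma_v)+\mu\log(1/r_v).$$
Multiply by $n_v$, sum over $v$, and use the product formula. ∎

**Lemma 2 (one pencil detects the height).** *Let $\overline H$ be nef. There is a nef and big $\overline A$ with the following property. For every $y\in Y(\overline{\mathbb Q})$, every rational $\epsilon>0$ and all sufficiently divisible $\ell$, there are $\sigma,\sigma'\in\widehat H^0(\ell(\overline H+\epsilon\overline A))$ such that*
$$\sigma(y)\ne0,\qquad h\big((\sigma'/\sigma)(y)\big)\ge\ell\,(h_{\overline H}(y)-\epsilon).$$

*Proof.* By taking powers, it suffices to treat one value of $\ell$.

*Step 1: reduction to an ample bundle.* By the definition of nefness, there are a quasi-projective model $\mathcal U$ of $Y$ and a nef $\overline A_0$ such that every $\overline H+\epsilon\overline A_0$ is a limit of nef hermitian $\mathbb Q$-line bundles in the boundary topology of $\mathcal U$. Fix a projective model $\mathcal X_0$ of $\mathcal U$, a boundary divisor $\overline F$, and an ample hermitian line bundle $\overline A_1$ on $\mathcal X_0$. Put $\overline A=\overline A_0+\overline A_1$.

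Write $\overline P\preceq\overline Q$ if some multiple of $\overline Q-\overline P$ has a small section not vanishing at $y$. Let $\psi:\mathcal X\to\mathcal X_0$ be a projective model that is an isomorphism over $Y$. Then every hermitian line bundle $\overline G$ on $\mathcal X$ satisfies $\overline G\preceq c\overline A_1$ for large $c$. Indeed, $\psi_*(G^{-1})\otimes A_1^{c}$ is globally generated for large $c$, which gives an integral section nonzero at $y$. We make it small by multiplying by a high power of a strictly small section of a multiple of $\overline A_1$, also nonzero at $y$.

Choose such a model $\mathcal X$, with smooth generic fiber, carrying a nef hermitian $\mathbb Q$-line bundle $\overline L_0$ with
$$-\epsilon'\overline F\le\overline H+\epsilon\overline A_0-\overline L_0\le\epsilon'\overline F.$$
Take $\epsilon'$ small. Then add a sufficiently small ample hermitian bundle, and smooth the metric by Richberg's theorem. We obtain an ample $\overline L$, with a smooth metric of positive curvature, such that
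$$\overline L\preceq\overline H+\epsilon\overline A,\qquad h_{\overline L}(y)>h_{\overline H}(y)-\epsilon.$$
It now suffices to find small sections $\sigma,\sigma'$ of some $\ell\overline L$, with $\sigma(y)\ne0$, for which $\ell^{-1}h((\sigma'/\sigma)(y))$ is as close to $h_{\overline L}(y)$ as we like.

*Step 2: many sections.* We use two standard properties of ample hermitian bundles [Z, Theorems 2.2 and 4.2]. For some $c>0$ and all large divisible $p$:

- the lattice $H^0(\mathcal X,pL)$ has a basis of sections of sup norm at most $e^{-cp}$;
- for each complex conjugate $z$ of $y$, some complex section of $pL$ has sup norm at most $1/2$ and norm at least $e^{-o(p)}$ at $z$.

Take the real or imaginary part of the latter section and round its coordinates in the basis. This gives an integral section of sup norm less than $1$ and of norm at least $e^{-o(p)}$ at $z$.

Let $\tau_0,\dots,\tau_r$ consist of these sections and the basis, ordered so that $\tau_0(y)\ne0$. For large $p$ they generate $pL$ on $\mathcal X$. Putting $z_i=(\tau_i/\tau_0)(y)$, we get
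$$h(z_0:\dots:z_r)\ge p\,h_{\overline L}(y)-o(p).$$

*Step 3: two sections.* Fix a large $p$. Let $\Sigma$ be the finite set of places with $\max_i|z_i|_v>1$. For integers $1\le\lambda\le r\,\#\Sigma+1$, put $w_\lambda=\sum_i\lambda^iz_i^{\,j}$.

By inverting Vandermonde matrices we find $c'>0$, independent of $j$, such that for each $v\in\Sigma$ at most $r$ values of $\lambda$ satisfy $|w_\lambda|_v<c'\max_i|z_i|_v^{\,j}$. Some $\lambda$ avoids all these values. For that $\lambda$,
$$h(w_\lambda)\ge j\,h(z_0:\dots:z_r)-O(1).$$
For large $j$, the sections $\sigma=\tau_0^{\,j}$ and $\sigma'=\sum_i\lambda^i\tau_i^{\,j}$ of $jp\overline L$ are small, and their ratio at $y$ is $w_\lambda$. ∎

For the third lemma, assume the hypotheses of Theorem D, with the $b_i$ invertible on $Y$. Put $\overline N=\overline M+\overline H$.

Expand $(\overline M+t\overline B)^{n+1}$. By (2), the terms in which some $\overline B_i$ is repeated vanish. By (ii), so do the terms that omit some $\overline B_i$. Hence (i) gives $k\le n+1$ and $\overline M^{\,n+1-k}\overline B_1\cdots\overline B_k>0$, and
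$$(\overline M+t\overline B)^{n+1}=t^k\,(\overline M+\overline B)^{n+1}.\tag{3}$$
For integrable $\overline D$ we can therefore define
$$\deg_i\overline D=\frac{\overline D\cdot\overline N^{\,n+1-k}\cdot\prod_{j\ne i}\overline B_j}{\overline N^{\,n+1-k}\cdot\prod_j\overline B_j}.$$
By (ii) and (2),
$$\deg_i\overline M=\deg_i\overline H=0,\qquad\deg_i\overline B_j=\delta_{ij}.\tag{4}$$
By (P1), $\deg_i\overline D\ge0$ if $\overline D$ is nef or has a nonzero small section.

**Lemma 3 (uniqueness of digits).** *Let $q,e\ge1$ be integers and put $I=\{0,\dots,q-1\}^k$. Let $\overline D$ be integrable and trivialized, with $\deg_i(\overline D+kq\overline E)<e$ for all $i$. If $s_\alpha\in\widehat H^0(\overline D)$ and*
$$\sum_{\alpha\in I}b_1^{e\alpha_1}\cdots b_k^{e\alpha_k}\,s_\alpha=0,$$
*then every $s_\alpha$ is zero.*

*Proof.* For $k=0$ there is nothing to prove. Otherwise write the sum as $\sum_{j<q}b_k^{ej}t_j$, collecting the terms with $\alpha_k=j$. Each $t_j$ is a small section of
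$$\overline D'=\overline D+eq\sum_{i<k}\overline B_i+(k-1)q\overline E.$$
Suppose some $t_j$ is nonzero, and let $j_0$ be the least such index. Put
$$t=b_k^{-e}\,t_{j_0}=-\sum_{j>j_0}b_k^{e(j-j_0-1)}t_j.$$
Use the first expression where $|b_k|\ge1$ and the second where $|b_k|\le1$. This shows that $t$ is a nonzero small section of $\overline D'+q\overline E-e\overline B_k$. But by (4), $\deg_k$ of this bundle equals $\deg_k(\overline D+kq\overline E)-e$, which is negative. This is a contradiction.

So all $t_j$ vanish. Repeat the argument for each $t_j$ with $b_{k-1}$, and so on. ∎

## 4. Proof of Theorem D

**Step 1: the open set.** Shrink $Y$ so that it is smooth, the $b_i$ are invertible, $M$ and $H$ are trivial, and there is an étale map $x:Y\to\mathbb A^n$. Take $\overline A$ from Lemma 2. Shrinking again, trivialize $\overline A$ by a small section of a multiple, so that $g_{\overline A}\ge0$. Put
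$$\overline X=\overline B(x_1)+\dots+\overline B(x_n)+2\overline E.$$

By (i) and (P2), for some integer $a\ge1$ a multiple of $a(\overline M+\overline B)-\overline H-\overline A-\overline X$ has a nonzero small section. Replace $\overline M$ by $a\overline M$ and $b_i$ by $b_i^a$. This preserves (i) and (ii), because bigness of a positive combination of nef bundles does not depend on the coefficients. We now have
$$0\ne\rho\in\widehat H^0\big(p(\overline M+\overline B-\overline H-\overline A-\overline X)\big)$$
for some $p\ge1$. Shrink $Y$ so that $\rho$ is invertible. We claim that $h_{\overline H}\le h_{\overline M}$ on $Y(\overline{\mathbb Q})$.

**Step 2: parameters.** Suppose that $h_{\overline H}(y)>h_{\overline M}(y)$. Choose $\gamma>0$ and an integer $q\ge1$ such that $\overline D=\overline M+\frac1q(\overline B+\overline E)$ satisfies
$$h_{\overline D}(y)+3\gamma\le h_{\overline H}(y).\tag{5}$$
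Let $C_1$ be the constant of Lemma 1 for $(\overline D,y,\gamma)$, and put $\eta=\min\{1,\gamma/C_1\}$. Fix an integer $c\ge1$ with $c>\deg_i\overline A$ for all $i$.

Now let $\epsilon$ be rational with $0<\epsilon<\min\{1,\gamma\}$. Note that $q$, $\eta$ and $c$ do not depend on $\epsilon$. Let $\ell$ be large and sufficiently divisible, and take $\sigma,\sigma'$ from Lemma 2. Put
$$e=\ell\Big(\frac1q+c\epsilon\Big),\qquad G=\widehat H^0\Big(\ell\big(\overline M+\tfrac1q\overline B\big)\Big),\qquad\overline M_\epsilon=\overline M+(1+qc\epsilon)\overline B+\epsilon\overline E.$$
With $I=\{0,\dots,q-1\}^k$ and $\mathbf s=(s_\alpha)_{\alpha\in I}$, write
$$[\mathbf s]=\sum_{\alpha\in I}b_1^{e\alpha_1}\cdots b_k^{e\alpha_k}s_\alpha.$$

Let $J$ be the set of functions $\rho^{\ell/p}P(x)$, where $P$ is a polynomial of total degree less than $\eta\ell$ with integer coefficients in $[0,2^\ell)$. Then
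$$\log\#J\ge\frac{\eta^n\log2}{n!}\,\ell^{n+1}.\tag{6}$$
For large $\ell$, each $P(x)$ is a small section of $\ell\overline X$. Since $g_{\overline A}\ge0$, both $\sigma u$ and $\sigma'u$ are small sections of $\ell(\overline M+\overline B)$ for every $u\in J$. For $\mathbf s\in G^I$, each of the $q^k$ terms of $[\mathbf s]$ is a small section of $\ell(\overline M+(1+qc\epsilon)\overline B)$. So for large $\ell$ we have a map
$$\Phi:J\times G^I\times G^I\longrightarrow\widehat H^0(\ell\overline M_\epsilon)^2,\qquad(u,\mathbf s,\mathbf s')\longmapsto\big(\sigma u+[\mathbf s],\ \sigma'u+[\mathbf s']\big).$$

**Step 3: $\Phi$ is injective for large $\ell$.** Let $(u,\mathbf s,\mathbf s')$ be the difference of two elements with the same image, so that
$$\sigma u+[\mathbf s]=0,\qquad\sigma'u+[\mathbf s']=0.\tag{7}$$
Eliminating $u$ gives $[\sigma'\mathbf s-\sigma\mathbf s']=0$. Each digit $\sigma's_\alpha-\sigma s'_\alpha$ is a small section of
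$$\ell\big(\overline M+\overline H+\epsilon\overline A+\tfrac1q\overline B\big)+2\overline E.$$
By (4), $\deg_i$ of this bundle is $\ell(1/q+\epsilon\deg_i\overline A)+O(1)$. For large $\ell$ this is less than $e$, even after adding $kq\overline E$. Lemma 3 gives
$$s'_\alpha=(\sigma'/\sigma)\,s_\alpha\qquad\text{for all }\alpha\in I.$$

Both $s_\alpha$ and $s'_\alpha$ are differences of two elements of $G$, so they are small sections of $\ell\overline D$. If $s_\alpha\ne0$, Lemmas 1 and 2 give
$$\ell\,(h_{\overline H}(y)-\gamma)\le\ell\,(h_{\overline D}(y)+\gamma)+C_1\operatorname{ord}_y(s_\alpha).$$
By (5), $\operatorname{ord}_y(s_\alpha)\ge\eta\ell$ for every $\alpha$.

Since $\sigma(y)\ne0$, equation (7) now shows that $\operatorname{ord}_y(u)\ge\eta\ell$. But $u=\rho^{\ell/p}P(x)$ with $\deg P<\eta\ell$, where $\rho(y)\ne0$ and $x$ is étale at $y$. Hence $u=0$.

Then $[\mathbf s]=[\mathbf s']=0$. The digits $s_\alpha,s'_\alpha$ are small sections of $\ell(\overline M+\frac1q\overline B)+\overline E$, so Lemma 3 gives $\mathbf s=\mathbf s'=0$.

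**Step 4: counting.** By injectivity,
$$\log\#J+2q^k\log\#G\le2\log\#\widehat H^0(\ell\overline M_\epsilon).$$
Let $\ell\to\infty$. By (6) and (P2),
$$(n+1)\,\eta^n\log2+2q^k\big(\overline M+\tfrac1q\overline B\big)^{n+1}\le2\,\overline M_\epsilon^{\,n+1}.$$
By (3), the second term on the left equals $2(\overline M+\overline B)^{n+1}$. The right side tends to this same number as $\epsilon\to0$. Thus $\eta\le0$, a contradiction. ∎

## 5. A uniform fundamental inequality

Let $S$ be a variety. Let $X\subset\mathbb P^N\times S$ be a closed subscheme, flat over $S$, with geometrically integral fibers of dimension $r\ge1$. Let $\overline L$ be a nef adelic line bundle on $X$ with $L$ relatively ample. For $s\in S(\overline{\mathbb Q})$ put
$$h_{\overline L}(X_s)=\frac{(\overline L|_{X_s})^{r+1}}{(r+1)\,[\mathbb Q(s):\mathbb Q]\,\deg_L X_s},$$
where the intersection number is computed over $\mathbb Q(s)$.

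**Theorem E.** *There are $\varepsilon>0$ and $\Delta$ such that, for every $s\in S(\overline{\mathbb Q})$, the set*
$$\Sigma_s=\{x\in X_s(\overline{\mathbb Q}):h_{\overline L}(x)<\varepsilon\,h_{\overline L}(X_s)\}$$
*lies on a hypersurface of degree at most $\Delta$ that does not contain $X_s$.*

*Proof.* The hypotheses are preserved by restriction to closed subvarieties of $S$. By Noetherian induction, it suffices to prove the statement over a dense open subset. So assume that $S$ is smooth and affine.

Put $\overline H=\langle\overline L\rangle^{r+1}$. By (P3), it is nef, and $h_{\overline H}(s)$ is a fixed positive multiple of $h_{\overline L}(X_s)$.

The fiber power $X^m$ over $S$ is integral. On it put $\overline M_m=\overline L_1+\dots+\overline L_m$, where $\overline L_j$ is pulled back from the $j$-th factor. We omit pullbacks from $S$ in the notation.

*Choice of pencils.* Let $k\ge0$ be minimal such that $\overline M_m+\sum_{i\le k}\overline B(b_i)$ is big on $X^m$ for some $m\ge1$ and some $b_1,\dots,b_k\in\mathbb Q(S)^\times$.

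Such a $k$ exists. Take $m=1$, and take for the $b_i$ a transcendence basis $t$ of $\mathbb Q(S)$ together with the constant $2$. By (P3),
$$\overline L^{\,r}\cdot\prod_i\overline B(b_i)=\deg_L(X/S)\,[\mathbb Q(S):\mathbb Q(t)]\,\log2>0.$$

Fix $m$ and $b_1,\dots,b_k$ realizing the minimum. Hypothesis (i) of Theorem D holds on $X^m$ with $\overline M=\overline M_m$.

*Hypothesis (ii).* Put $n=\dim X^m$ and $\overline B'=\overline B-\overline B_i$. Suppose that $\overline M_m+\overline H+\overline B'$ is big. Then for some $j\ge0$,
$$\overline H^{\,j}\cdot(\overline M_m+\overline B')^{n+1-j}>0.$$
Apply the first formula of (P3) $j$ times, over the smooth loci of the successive fiber powers. It identifies this number with
$$\overline L_{m+1}^{\,r+1}\cdots\overline L_{m+j}^{\,r+1}\cdot(\overline M_m+\overline B')^{n+1-j}\qquad\text{on }X^{m+j}.$$
This is a term in the expansion of the top self-intersection of $\overline M_{m+j}+\overline B'$, and all the terms are nonnegative. So $\overline M_{m+j}+\overline B'$ is big. This contradicts the minimality of $k$.

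*Conclusion.* By Theorem D, there are $C>0$ and a proper closed subset $W\subset X^m$ such that
$$h_{\overline L}(X_s)\le C\sum_{j=1}^mh_{\overline L}(x_j)\qquad\text{for all }(x_1,\dots,x_m)\in X_s^m\setminus W.$$
With $\varepsilon=1/(Cm)$, this gives $\Sigma_s^m\subset W$.

Choose a multihomogeneous form $F$ over $\mathcal O(S)$, of some multidegree $(\Delta,\dots,\Delta)$ with $\Delta\ge1$, that vanishes on $W$ but not on $X^m$. After shrinking $S$, it does not vanish identically on any fiber $X_s^m$.

Let $R_s$ be the degree $\Delta$ part of the homogeneous coordinate ring of $X_s$. Then $F$ defines a nonzero element of $R_s^{\otimes m}$ that vanishes on $\Sigma_s^m$. Suppose that no nonzero element of $R_s$ vanishes on $\Sigma_s$. Then the evaluations at points of $\Sigma_s$ span the dual of $R_s$, so their tensor products span the dual of $R_s^{\otimes m}$. This is a contradiction. Hence some nonzero element of $R_s$ vanishes on $\Sigma_s$. ∎

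## 6. Dynamical consequences

**Proof of Theorem B.** For $\dim V=0$ the set is empty once $\varepsilon\le1$. The geometrically integral subvarieties of positive dimension and degree at most $D$ have finitely many Hilbert polynomials. They are therefore the fibers of finitely many flat families. Take the product of each base with the parameter space of (P4), and apply Theorem E to $\overline L_f$ over each irreducible component. ∎

**Proof of Corollary C.** Use induction on $\dim V$, for all $D$ at once. If $\hat h_f(V)=0$, take $Z=V$. If $V$ is a point of positive height, take $Z=\emptyset$.

Otherwise, let $V_1,\dots,V_t$ be the components of the intersection of $V$ with the hypersurface of Theorem B. By Bézout's theorem, $\sum\deg V_j\le D\Delta$. Outside the $V_j$ we have $\hat h_f\ge\varepsilon\hat h_f(V)>0$. Take for $Z$ the union of the sets attached to the $V_j$ by induction. ∎

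To pass from $\overline{\mathbb Q}$ to $\mathbb C$ we need a specialization lemma. Its main point is a special case of Shang's criterion [Sh, Theorem 1.2]. We include a direct proof.

**Lemma 4.** *Let $T$ be a variety, let $g$ be a family of endomorphisms of $\mathbb P^N$ over $T$ of degree at least $2$, and let $x\in\mathbb P^N(T)$. If $x_t$ is $g_t$-preperiodic for every $t\in T(\overline{\mathbb Q})$, then $x$ is $g$-preperiodic.*

*Proof.* We may assume that $r=\dim T\ge1$. Shrink $T$ so that $g$ has a homogeneous lift and there is an étale map $(b_1,\dots,b_r):T\to\mathbb A^r$. Put $b_0=2$. The bundle $\overline Q=\sum_{i=0}^r\overline B(b_i)$ is nef and big. The bundle $\overline P=x^*\overline L_g$ is nef, and $h_{\overline P}\equiv0$.

Suppose that $\overline P\cdot\overline Q^{\,r}>0$. By (2), the bundle $\overline P+\overline Q-\overline B(b_i)$ is then big for some $i$. By (P2),
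$$h(b_i(t))\le C\sum_{j\ne i}h(b_j(t))$$
on a dense open set. Choose $t$ in this set so that $b_j(t)$ is a root of unity for all $j\notin\{0,i\}$. If $i=0$, the inequality reads $\log2\le0$. If $i\ne0$, we may also take $b_i(t)$ to be an arbitrarily large integer, while the right side is $C\log2$. Both cases are impossible.

So $\overline P\cdot\overline Q^{\,r}=0$. This says that the canonical Moriwaki height of $x$ for the polarization $\overline Q$ is zero. By invariance of $\overline L_g$, the same holds at every point of the orbit of $x$. By (P5), the orbit is finite. ∎

**Proof of Theorem A.** There are finitely many pairs of degrees, so fix one. Apply Theorem E to $\overline L_f+\overline L_g$ on $\mathbb P^N\times S$, where $S$ parametrizes pairs of homogeneous lifts. Let $\Delta$ be the resulting bound.

*Maps over a number field $K$.* Suppose first that $(\overline L_f+\overline L_g)^{N+1}>0$ on $\mathbb P^N_K$. Common preperiodic points have height zero, so by Theorem E they lie on a hypersurface of degree at most $\Delta$.

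Suppose instead that this intersection number is zero. Apply Theorem D on $\mathbb P^N_K$ with
$$\overline M=\overline L_f,\qquad\overline H=\overline L_g,\qquad k=1,\qquad b_1=2.$$
Hypothesis (i) holds because $\overline L_f^{\,N}\cdot\overline E>0$, and (ii) is our assumption. So $\hat h_g\le C\hat h_f$ on a dense open set. Since $\operatorname{Prep}(f)$ is Zariski dense [F], so is $\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$. The theorem of Yuan–Zhang recalled in §1.1 gives $\operatorname{Prep}(f)=\operatorname{Prep}(g)$.

*Maps over $\mathbb C$.* Suppose that no nonzero form of degree $\Delta$ vanishes on $\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$. Then the same is true of a finite subset $\Sigma$, and this is expressed by the nonvanishing of a determinant.

Let $x\in\operatorname{Prep}(f)$. Choose a finitely generated $\mathbb Q$-algebra $R\subset\mathbb C$ over which $f$, $g$, $x$ and the points of $\Sigma$ are defined, and in which this determinant is invertible. Put $T=\operatorname{Spec}R$.

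For every $t\in T(\overline{\mathbb Q})$, the specialization of $\Sigma$ consists of common preperiodic points of $f_t$ and $g_t$, and it lies on no hypersurface of degree at most $\Delta$. By the number field case, $\operatorname{Prep}(f_t)=\operatorname{Prep}(g_t)$. Hence $x_t$ is $g_t$-preperiodic for every $t$, and Lemma 4 gives $x\in\operatorname{Prep}(g)$. By symmetry, $\operatorname{Prep}(f)=\operatorname{Prep}(g)$. ∎
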